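\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{theorem}{section}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{{\mathbb Z}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Pb}{{\mathbb P}}
\newcommand{\E}{{\mathbb E}}
\newcommand{\CC}{{\mathsf C}}
\newcommand{\Nc}{{\mathcal N}}
\newcommand{\hh}{{\mathfrak h}}
\newcommand{\one}{{\mathbf 1}}
\newcommand{\ub}{\bar u}
\newcommand{\la}{\lambda}
\newcommand{\ot}{\otimes}
\newcommand{\un}[1]{\langle #1\rangle}

\begin{document}

\begin{center}
{\Large{\bf Tau functions and superdiffusion in the box-ball system}}
\vspace{3mm}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

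\begin{quotation}
{\small A}{\tiny BSTRACT:}
{\small
We prove that the $A^{(1)}_n$ box-ball system with $n\ge2$, started from a uniformly random state, has dynamical exponent $3/2$. The number of balls of one color that cross the characteristic line up to time $t$ has variance $(c+o(1))t^{2/3}$ with $0<c<\infty$. Under the $1:2:3$ scaling the height function converges to a deterministic, reversible flow on Wiener space. The proof treats the ultradiscrete tau function of the combinatorial Bethe ansatz as the ground state energy of a random convex lattice model.}
\end{quotation}

\section{Introduction}

The box-ball system \cite{TS} is an integrable vertex model at $q=0$ \cite{HHIKTT,FOY}. Its action-angle variables are the rigged configurations of Kerov, Kirillov and Reshetikhin \cite{KKR,KR,KOSTY}. Kuniba, Sakamoto and Yamada \cite{KSY} solved its initial value problem by an ultradiscrete tau function, which is a maximum over all subsets of the solitons. For finitely many solitons, the long time behavior can be read off from their formula. It is much less clear what the formula says at positive density, where the maximum runs over infinitely many interacting variables.

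A central problem about integrable systems at positive density is {\em superdiffusion}. In the isotropic Heisenberg chain at infinite temperature, a disturbance of the spin spreads over a distance $t^{2/3}$ rather than $t^{1/2}$. One says that the dynamical exponent is $3/2$. This was found numerically \cite{Z,LZP} and observed in experiments \cite{W,R}. It is expected for all integrable lattice models, quantum or classical, with a continuous non-abelian symmetry \cite{KP,IDGVW}; see the review \cite{BGI}. Gopalakrishnan and Vasseur \cite{GV} explained the exponent by a self-consistent argument with large Bethe strings. Lower bounds on the spreading have been derived from conservation laws under hydrodynamic hypotheses \cite{IDMP,D}. The exponent $3/2$ is a theorem for stochastic dynamics such as the exclusion process \cite{FS,BS}. We know of no proof for a reversible deterministic lattice dynamics in equilibrium.

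Random box-ball systems have been studied intensively. For $n=1$ there are results on invariant measures, soliton decompositions, the hydrodynamic limit and tagged solitons \cite{CKST,FNRW,FG,MSSS,CS,OSS}. For general $n$ the soliton densities and lengths are known \cite{KLO,KL,LLPS}, and generalized hydrodynamics has been worked out on the physical level \cite{KMP1,KMP2}. The transport found in these works is ballistic, with diffusive corrections.

We consider the system with $N=n+1\ge3$ letters and a carrier of capacity $l\ge2$, in the state where all letters are independent and uniform. Let $h(x,t)$ be its height function and put $v=l(l+N)/(N+1)$. Our main result, Theorem \ref{th:main}, states that
\begin{equation*}
K^{-1}h(K^2x+vK^3s,\;K^3s)
\end{equation*}
has a nontrivial limit as $K\to\infty$. Up to the unit of time, the limit does not depend on $l$. In particular the current through the line $x=vt$ has variance asymptotic to a positive multiple of $t^{2/3}$, and the two-point function spreads on the scale $t^{2/3}$ (Corollary \ref{co:main}). The exponents are those of the KPZ class, but the limit is of a different kind from the KPZ fixed point \cite{MQR}. It has no noise: it is a function of its Brownian initial condition, and it can be run backwards.

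The mechanism is that of \cite{GV}. In the frame moving with velocity $v$, solitons of size $k$ have the following orders of magnitude.

\begin{center}
\begin{tabular}{c|c|c|c}
number per site & height & length & speed\\
\hline
$k^{-3}$ & $k$ & $k^2$ & $k^{-1}$
\end{tabular}
\end{center}

\noindent
The largest solitons that travel their own length in time $t$ therefore have size $t^{1/3}$. The last entry comes from the second exponent of $sl_{n+1}$, so it is absent for $n=1$.

Three ingredients turn this picture into a proof. First, the tau function of \cite{KSY} is the ground state energy of an $L^\natural$-convex function. This yields a comparison principle, although the dynamics is not monotone in the initial state. Second, we determine the law of the rigged configuration as seen from a typical site. Outside explicit windows its occupation numbers are independent and geometric. For $n=1$ the geometric law goes back to \cite{FG}, and for general $n$ its parameters are those of the thermodynamic Bethe ansatz of \cite{KLO}. Third, a multiscale argument shows that the ground state stays close to the solution of a linear equation. This is the dressing equation of generalized hydrodynamics \cite{KMP1,KMP2}, and in our state it can be solved by separation of variables.

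The paper is arranged as follows. Section \ref{sec:bbs} defines the model and states the results. Section \ref{sec:tau} develops the convexity of the tau function. Section \ref{sec:rc} describes the rigged configuration of a random state. Section \ref{sec:fl} contains the fluctuation estimates, and Section \ref{sec:proof} proves the main theorem. Section \ref{sec:sum} is a summary.

We write $A\lesssim B$ or $A=O(B)$ if $|A|\le CB$, and $A\asymp B$ if $A$ and $B$ are positive and comparable. These constants, and the positive constants $c$, depend only on $N$ unless stated otherwise.

\section{Box-ball system at infinite temperature}\label{sec:bbs}

\subsection{Time evolutions}
Put $N=n+1$. A carrier of capacity $k$ is an element of the crystal
\[
B_k=\{c\in\Z_{\ge0}^N\mid c_1+\cdots+c_N=k\},
\]
viewed as a multiset of letters $1,\ldots,N$. When the carrier meets a letter $b$, it puts down the first of $b-1,b-2,\ldots,b-N$ (mod $N$) that it contains, and then picks up $b$. This is the combinatorial $R:B_k\ot B_1\to B_1\ot B_k$ \cite{NY}. It is a bijection and commutes with the cyclic permutation of the letters. Its inverse is the same rule with the order of the letters reversed.

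After meeting $k$ equal letters, the carrier consists of that letter only. Hence if a word $\eta\in\{1,\ldots,N\}^\Z$ has such runs arbitrarily far to the left, a carrier moving to the right has a well defined state $c(x)$ on each bond $(x,x+1)$. We denote the word it leaves behind by $T_k\eta$. The map $T_1$ is the shift to the right. On words with finitely many letters other than $1$, the $T_k$ are the usual commuting time evolutions of the box-ball system \cite{FOY,HHIKTT}.

Let $\Pb$ be the measure under which the $\eta_x$ are independent and uniform. Since $R$ is a bijection, the uniform law is invariant for the Markov chain $c(x)$. The chain forgets its initial state, so $c(x)$ is uniform. Using bijectivity again, we see that $T_k$ preserves $\Pb$. The inverse $T_k^{-1}$ is given by a carrier moving to the left.

The maps $T_k^{\pm1}$ and their compositions are {\em finitary}. That is, each output letter and each carrier is determined by the letters in an almost surely finite window. Identities valid for finite words therefore hold $\Pb$-almost surely. In particular the $T_k$ commute.

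\subsection{Height function}
Let $m=\sum_jm_j\un j$ be a finitely supported sequence of integers, where $\un j$ is the $j$th unit sequence. Put $\eta^m=\prod_jT_j^{-m_j}\eta$. Define $H(m)=H(m;\eta)\in\R^N$ by $H(0)=0$ and
\begin{equation}\label{eq:H}
H(m)-H(m-\un k)=c(0)-\frac kN\one,
\end{equation}
where $c$ is the carrier of $T_k$ acting on $\eta^m$ and $\one=(1,\ldots,1)$. For a finite word and $b\ge2$, the number $H_b(m)+\frac1N\sum_jjm_j$ is the number of letters $b$ on the sites $\le0$ in $\eta^m$, minus the same number in $\eta$. So the definition is consistent. We have $\E H(m)=0$ and
\begin{equation}\label{eq:coc}
H(m+m';\eta)=H(m;\eta)+H(m';\eta^m).
\end{equation}

Fix $l$ and let $\eta(t)=T_l^t\eta$. The {\em height function} is
\[
h(x,t)=H(x\un1-t\un l),
\]
extended to $\R^2$ by piecewise linear interpolation. Its spatial increments are
\[
h_b(x,t)-h_b(x-1,t)=1_{\{\eta_x(t)=b\}}-1/N.
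\]
Thus $-h_b(x,t)$ is the centered number of letters $b$ that cross the segment from $(0,0)$ to $(x,t)$.

\subsection{Main theorem}
Put
\begin{equation}\label{eq:v}
v=\frac{l(l+N)}{N+1},\qquad \chi=\frac{2(l-1)}{N+2}\,v,
\end{equation}
and
\[
\hh_K(x,s)=K^{-1}h\bigl(K^2x+vK^3s/\chi,\;K^3s/\chi\bigr).
\]

\begin{theorem}\label{th:main}
Let $n\ge2$ and $l\ge2$.
\begin{enumerate}
\item As $K\to\infty$, the field $\hh_K$ converges in law, locally uniformly on $\R^2$, to a continuous field $\hh$. All moments of its values converge. The law of $\hh$ depends only on $n$, and it is invariant under $\hh(x,s)\mapsto\rho^{-1}\hh(\rho^2x,\rho^3s)$ for $\rho>0$.
\item $B=\hh(\cdot,0)$ is a two-sided Brownian motion with covariance matrix $(\delta_{bb'}/N-1/N^2)$, and $\hh$ is a measurable function of $B$. The maps $\Phi_s:B\mapsto\hh(\cdot,s)-\hh(0,s)$ preserve the law of $B$, and $\Phi_s\Phi_{s'}=\Phi_{s+s'}$ almost surely for all $s,s'\in\R$.
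\item The number $c_n=\E\,\hh_b(0,1)^2$ does not depend on $b$, and $0<c_n<\infty$.
\end{enumerate}
\end{theorem}

Let $G(x,t)=\Pb(\eta_x(t)=b,\ \eta_0(0)=b)-N^{-2}$ be the two-point function.

\begin{corollary}\label{co:main}
As $t\to\infty$,
\[
\operatorname{Var}h_b(vt,t)=(c_n+o(1))(\chi t)^{2/3}.
\]
For every smooth compactly supported $g$,
\[
\sum_{x\in\Z}g\Bigl(\frac{x-vt}{(\chi t)^{2/3}}\Bigr)G(x,t)\longrightarrow\frac12\int g''(x)\,\E\,\hh_b(x,1)^2\,dx .
\]
The limiting distribution is not the initial one, $g\mapsto\frac{N-1}{N^2}g(0)$.
\end{corollary}

\section{Tau function as a ground state energy}\label{sec:tau}

\subsection{Rigged configurations and the tau function}
Let $\CC$ be the Cartan matrix of $A_n$. Its indices $a=1,\ldots,n$ are called colors. Put $\varrho^a=a(N-a)$, so that $\CC\varrho=2\cdot\one$. We write $e_1\in\R^n$ for the first unit vector.

A word is {\em highest} if every prefix contains at least as many letters $b$ as letters $b+1$, for all $b$. The KKR bijection \cite{KKR,KR} identifies the highest words $w$ of length $L$ with rigged configurations. A rigged configuration consists of multiplicities $\mu^a_k\ge0$ ($k\ge1$), almost all zero, and riggings
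\begin{equation}\label{eq:rc}
0\le r^a_{k,1}\le\cdots\le r^a_{k,\mu^a_k}\le p^a_k,\qquad
p_k=Le_1-\sum_j\min(k,j)\,\CC\mu_j .
\end{equation}
All the vacancy numbers $p^a_k$ are nonnegative, and $\sum_kk\mu^a_k\le L$. We refer to the riggings with given $(a,k)$ as a {\em family}. We place $w$ on the sites $1,\ldots,L$ and fill the other sites with $1$.

Let $z=(z_k)_{k\ge1}$ be a finitely supported sequence in $\Z^n$, and put $\nu_k=z_k-z_{k+1}$. If $0\le\nu^a_k\le\mu^a_k$ for all $a,k$, set
\begin{equation}\label{eq:F}
F(z)=\frac12\sum_k(z_k,\CC z_k)+\sum_{a,k}\bigl(r^a_{k,1}+\cdots+r^a_{k,\nu^a_k}\bigr).
\end{equation}
Otherwise set $F(z)=+\infty$. For a real array $f=(f^a_k)$, called a {\em force}, put
\[
F_f(z)=F(z)-(f,z),\qquad V(f)=-\min_zF_f(z).
\]
For $1\le k\le\infty$, let $I^a_k$ be the force equal to $1$ at $(a,j)$ for $j\le k$ and to $0$ elsewhere. Put $f(m)=\sum_jm_jI^1_j$.

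For carriers $c,c'$ the non-winding number is
\begin{equation}\label{eq:Q}
Q(c,c')=\min_{1\le i\le N}(c_1+\cdots+c_{i-1}+c'_{i+1}+\cdots+c'_N).
\end{equation}
For a finite tensor product $\pi$ of elements of crystals $B_j$, let $E_k(\pi)$ be the sum of the values of $Q$ met by a carrier that starts as $1^k\in B_k$ and passes through $\pi$. By the Yang-Baxter equation for affine crystals, $E_k(\pi)$ does not change when $\pi$ is reordered by the combinatorial $R$ \cite[Section 4.3]{KSY}.

\begin{proposition}[\cite{KSY,KOSTY}]\label{pr:ksy}
Let $f=xI^1_1+f(m)$, and let $\pi$ be the part of $w^m$ on the sites $\le x$. Then
\begin{align}
\#\{\text{letters}>a\text{ in }\pi\}&=V(f)-V(f-I^a_\infty),\label{eq:ksy1}\\
E_k(\pi)&=V(f)-V(f-I^1_k).\label{eq:ksy2}
\end{align}
\end{proposition}

\begin{proof}
The tau functions of \cite{KSY} are maxima over subsets of the rows of the rigged configuration. Let $z^a_k$ be the number of chosen rows of color $a$ and length $\ge k$. Among rows of equal length it is best to choose those with the smallest riggings. The definitions in \cite[Section 2.4]{KSY} then become
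\[
\tau_{x,n+1}=V(xI^1_1),\qquad \tau_{x,a}=V(xI^1_1-I^a_\infty).
\]
By \cite[Theorem 2.1]{KSY}, their difference counts the letters $>a$ on the sites $\le x$.

The evolution $T_j$ adds $\min(j,k)$ to each $r^1_{k,i}$ and changes nothing else \cite[Proposition 3.5]{KSY}. So it adds $(I^1_j,z)$ to $F$. The inverse evolutions are covered as well: after shifting $w$ and $x$ far to the right, all riggings remain nonnegative. This proves (\ref{eq:ksy1}). Finally, $E_k(\pi)$ is the decrease of $\tau_{x,n+1}$ under $T_k$, by \cite[Proposition 4.8 and Theorem 6.12]{KSY}.
\end{proof}

\subsection{Convexity}
We have $(z_k,\CC z_k)=\sum_{a=0}^n(z^a_k-z_k^{a+1})^2$, with $z^0_k=z^N_k=0$, and the riggings are nondecreasing. So $F_f$ is a sum of convex functions of single coordinates and of differences of two coordinates. Such a function is $L^\natural$-convex \cite[Chapter 7]{M}. We need two consequences.

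First, $F_f$ is submodular, so it has a least minimizer $z(f)$. Second, $z=z(f)$ if and only if $F(z)<\infty$ and
\begin{equation}\label{eq:crit}
F_f(z+1_X)\ge F_f(z),\qquad F_f(z-1_X)>F_f(z)
\end{equation}
for all nonempty finite sets $X$ of pairs $(a,k)$. This is the local optimality criterion \cite[Theorem 7.14]{M}, applied to a slightly smaller force.

Put $\nu_k(f)=z_k(f)-z_{k+1}(f)$ and
\begin{equation}\label{eq:u}
u_k(f)=\sum_{j\le k}\bigl(f_j-\CC z_j(f)\bigr),\qquad u_0(f)=0.
\end{equation}

\begin{lemma}\label{le:conv}
\begin{enumerate}
\item For every $(a,k)$,
\[
\#\{i\mid r^a_{k,i}<u^a_k(f)-k\}\le\nu^a_k(f)\le\#\{i\mid r^a_{k,i}\le u^a_k(f)+k\}.
\]
\item If $M$ is a positive integer and $\sup|f-f'|\le M$, then $|z^a_k(f)-z^a_k(f')|\le M\varrho^a$.
\item If $f_j=f'_j$ for $j>k$ and $z_{k+1}(f)\le z_{k+1}(f')$, then $z_j(f)\le z_j(f')$ for all $j>k$.
\end{enumerate}
\end{lemma}

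\begin{proof}
(1) Take any $z$ with $F(z)<\infty$, define $u$ from it by (\ref{eq:u}), and write $\nu=\nu^a_k$. Adding $\pm I^a_k$ to $z$ changes $\nu^a_k$ by $\pm1$ and no other multiplicity. Whenever the rigging on the right exists, we find
\begin{equation}\label{eq:add}
\begin{split}
F_f(z+I^a_k)-F_f(z)&=k-u^a_k+r^a_{k,\nu+1},\\
F_f(z-I^a_k)-F_f(z)&=k+u^a_k-r^a_{k,\nu}.
\end{split}
\end{equation}
At a minimizer both differences are nonnegative, which gives (1).

(2) Let $z=z(f)$ and $z'=z(f')$. Write $z'-z-M\varrho=y-y'$, where $y,y'\ge0$ have disjoint supports. We compare $F_f(z+y)+F_{f'}(z'-y)$ with $F_f(z)+F_{f'}(z')$.

The rigging terms are submodular and invariant under adding $M\varrho$ to every $z_k$, so their sum does not increase. The quadratic terms change by $(y,\CC y')-M(y,\CC\varrho)\le-2M\sum y$, because the off-diagonal entries of $\CC$ are nonpositive. The linear terms change by at most $M\sum y$. Minimality forces $y=0$. Now exchange $f$ and $f'$.

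(3) On the levels $j>k$, replace $z(f)$ by the coordinatewise minimum and $z(f')$ by the coordinatewise maximum of the two. Level $k+1$ is unchanged. By submodularity the sum of the two energies does not increase, so both new sequences are minimizers. Since $z(f)$ is the least minimizer, it has not changed.
\end{proof}

Fix $f$. The {\em window} of the family $(a,k)$ is the interval $[u^a_k(f)-3k,\,u^a_k(f)+3k]$. We say that $r^a_{k,i}$ is {\em behind} if $i\le\nu^a_k(f)$, and {\em ahead} otherwise. By Lemma \ref{le:conv} (1), the riggings to the left of the window are behind, and those to the right are ahead.

\begin{lemma}\label{le:win}
The minimizer $z(f)$ is unchanged by each of the following order preserving changes of a family:
\begin{enumerate}
\item increasing riggings that are ahead, or decreasing riggings that are behind;
\item moving the riggings outside the window, each staying outside on its own side.
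\end{enumerate}
\end{lemma}

\begin{proof}
A change of type (1) does not decrease $F_f(z)-F_f(z(f))$ for any $z$.

For (2), let $\tilde F$ and $\tilde F'$ be the old and the new $F_f$, normalized to vanish at $z(f)$. Let $r'$ denote the new riggings. We check (\ref{eq:crit}). Take $z=z(f)\pm1_X$ with $\tilde F'(z)\ne\tilde F(z)$. Then $\nu^a_k$ differs from $\nu^a_k(f)$ by $\pm1$, and the rigging added or removed lies outside the window.

Suppose that one is added. It is then larger than $u^a_k(f)+3k$. The value of $u^a_k$ for $z$ differs from $u^a_k(f)$ by at most $2k$. By the second line of (\ref{eq:add}), applied with $r'$,
\[
\tilde F'(z)>\tilde F'(z-I^a_k)=\tilde F(z-I^a_k)\ge0.
\]
If a rigging is removed, use $z+I^a_k$ and the first line of (\ref{eq:add}).
\end{proof}

\subsection{Separation of scales}\label{subsec:sep}
The contribution to (\ref{eq:ksy1}) of the levels above $k$ is
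\[
D^a_k(f)=V(f-I^a_k)-V(f-I^a_\infty).
\]
Fix a site $x$, put $f^\circ=xI^1_1$, and let $\eta_y=w_{x+y}$. We write
\[
z(m)=z(f^\circ+f(m))-z(f^\circ),
\]
and define $\nu(m)$, $u(m)$ and $D^a_k(m)$ as the analogous differences. Put $H^a=\sum_{b>a}H_b$.

\begin{lemma}\label{le:sep}
Let $m$ and $m'$ be supported in $[1,k]$.
\begin{enumerate}
\item $H^a(m)=D^a_k(m)-(\CC^{-1}u_k(m))^a+O(k)$.
\item If $z_{k+1}(m)+2\varrho\le z_{k+1}(m')$, then $D^a_k(m)\le D^a_k(m')$.
\item Let $c$ be the carrier of $T_k$ acting on $\eta^m$. If $c_1(0)\ge j$, then $D^1_k(m+\un j)=D^1_k(m)$.
\end{enumerate}
\end{lemma}

\begin{proof}
The function $V$ is convex and piecewise linear, and $z(f)$ is a subgradient at $f$. Therefore
\begin{align*}
V(f)-V(f-I^a_k)&=\int_0^1\sum_{j\le k}z^a_j(f-sI^a_k)\,ds,\\
D^a_k(f)&=\int_0^1\sum_{j>k}z^a_j\bigl(f-(1-s)I^a_k-sI^a_\infty\bigr)\,ds.
\end{align*}
By Lemma \ref{le:conv} (2), the minimizers in both integrals differ from $z(f)$ by at most $\varrho$. The first line thus equals $\sum_{j\le k}z^a_j(f)+O(k)$. Moreover
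\[
\sum_{j\le k}z_j(m)=\CC^{-1}\Bigl(e_1\sum_jjm_j-u_k(m)\Bigr),\qquad(\CC^{-1}e_1)^a=\frac{N-a}N .
\]
With (\ref{eq:ksy1}) this proves (1). The second line and Lemma \ref{le:conv} (3) prove (2).

For (3), Proposition \ref{pr:ksy} shows that $D^1_k(f)$ is the number of letters $>1$ in $\pi$, minus $E_k(\pi)$. Let $\pi$ and $\pi'$ be the parts of $w^{m+\un j}$ and $w^m$ on the sites $\le x$. Then $1^j\ot\pi\simeq\pi'\ot c'$ for some $c'\in B_j$. Hence
\[
E_k(\pi)=E_k(1^j\ot\pi)=E_k(\pi')+Q(c(0),c').
\]
If $c_1(0)\ge j$, then (\ref{eq:Q}) gives $Q(c(0),c')=c'_2+\cdots+c'_N$. This is also the difference between the numbers of letters $>1$ in $\pi$ and $\pi'$.
\end{proof}

\section{Rigged configuration of a random state}\label{sec:rc}

\subsection{Linear equation}
Put
\begin{equation}\label{eq:lam}
\la^a_k=\frac{\varrho^a}{k(k+N)},\qquad
\theta^a_k=\frac{\la^a_k}{1+\la^a_k}=\frac{a(N-a)}{(k+a)(k+N-a)},
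\end{equation}
and $\Lambda_k=\operatorname{diag}(\la^a_k)$. It will turn out that $\la^a_k$ is the density of the riggings in the family $(a,k)$. Write $\Delta y_k=y_{k+1}-2y_k+y_{k-1}$. From (\ref{eq:u}),
\begin{equation}\label{eq:du}
\Delta u_k(m)=\CC\nu_k(m)-m_ke_1 .
\end{equation}
We therefore expect $u(m)$ to be close to the bounded solution $\ub(m)$ of
\begin{equation}\label{eq:lin}
\Delta\ub_k=\CC\Lambda_k\ub_k-m_ke_1\quad(k\ge1),\qquad\ub_0=0 .
\end{equation}

\begin{lemma}\label{le:uniq}
Let $\Lambda'_k$ be nonnegative diagonal matrices. A bounded solution of $\Delta d_k=\CC\Lambda'_kd_k$ with $d_0=0$ vanishes.
\end{lemma}

\begin{proof}
We have $\Delta(d_k,\CC^{-1}d_k)\ge2(d_k,\Lambda'_kd_k)\ge0$. A bounded, nonnegative, convex sequence that vanishes at $0$ is zero.
\end{proof}

The variables $a$ and $k$ in (\ref{eq:lin}) separate. The matrix $\CC\operatorname{diag}(\varrho)$ sends a function $\omega$ of $a$ to minus the second difference of $a(N-a)\omega$. This operator is triangular on polynomials. So it has eigenvectors $\omega_j$ of degree $j-1$ with eigenvalues $j(j+1)$, for $1\le j\le n$. They are orthogonal for the weights $\varrho^a$, and
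\[
\omega_1^a=1,\qquad\omega^a_2=N-2a .
\]
Write $e_1=\sum_j\alpha_j\omega_j$. By orthogonality $\alpha_j$ has the sign of $\omega^1_j$. Since $(\CC^{-1}\omega_j)^a=\varrho^a\omega_j^a/(j(j+1))$, we obtain
\begin{equation}\label{eq:pos}
\alpha_1(\CC^{-1}\omega_1)^a>0\ \text{ for all }a,\qquad
\alpha_2(\CC^{-1}\omega_2)^1>0\ \text{ if }n\ge2 .
\end{equation}

The $j$th component of the homogeneous equation is
\begin{equation}\label{eq:mode}
k(k+N)\,\Delta y_k=j(j+1)\,y_k .
\end{equation}
The operator on the left is triangular on the polynomials divisible by $k(k+N)$. Hence (\ref{eq:mode}) has a polynomial solution $\varphi_j$ of degree $j+1$ with $\varphi_j(0)=0$ and $\varphi_j(1)=1$. By the recursion it is convex and increasing on $\Z_{\ge0}$. In particular
\begin{equation}\label{eq:phi}
\varphi_1(k)=\frac{k(k+N)}{N+1},\qquad\varphi_2(k)=\frac{2k+N}{N+2}\,\varphi_1(k).
\end{equation}
Thus the constants (\ref{eq:v}) are $v=\varphi_1(l)$ and $\chi=\varphi_2(l)-\varphi_1(l)$.

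A second solution, with Wronskian $1$, is
\[
\psi_j(k)=\varphi_j(k)\sum_{i\ge k}\frac1{\varphi_j(i)\varphi_j(i+1)} .
\]
For $k\ge1$ we have
\begin{equation}\label{eq:asy}
\begin{aligned}
\varphi_j(k)&\asymp k^{j+1},&\qquad\varphi_j(k+1)-\varphi_j(k)&\asymp k^j,\\
\psi_j(k)&\asymp k^{-j},&\psi_j(k)-\psi_j(k+1)&\asymp k^{-j-1}.
\end{aligned}
\end{equation}
The last estimate follows by summing $\Delta\psi_j$ over the levels above $k$. The bounded solution of (\ref{eq:lin}) is
\begin{equation}\label{eq:ubar}
\ub_k(m)=\sum_{j=1}^n\alpha_j\omega_j\sum_im_i\,\varphi_j(\min(i,k))\,\psi_j(\max(i,k)).
\end{equation}
If $m$ is supported in $[1,k]$, it reduces to
\begin{equation}\label{eq:A}
\ub_k(m)=\sum_{j=1}^n\alpha_j\omega_jA_j(m)\psi_j(k),\qquad A_j(m)=\sum_im_i\varphi_j(i).
\end{equation}

\subsection{Law of large numbers}
Let $w$ be uniform among the highest words of length $L$, and let $x$ be an independent uniform integer in $[L/3,2L/3]$. We keep the notation of Section \ref{subsec:sep} and put $\sigma=\ub(\un1)$. The limits of $\mu$ and $p$ in the next lemma agree with \cite{KLO,KL}.

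\begin{lemma}\label{le:lln}
As $L\to\infty$, the law of $\eta$ converges to $\Pb$. For each $(a,k)$ we have $\sigma^a_k>0$ and, in probability,
\[
\frac{p^a_k}L\to\sigma^a_k,\qquad\frac{u^a_k(f^\circ)}x\to\sigma^a_k,\qquad
\frac{\mu^a_k}L\to\la^a_k\sigma^a_k,\qquad\frac{\nu^a_k(f^\circ)}x\to\la^a_k\sigma^a_k .
\]
\end{lemma}

\begin{proof}
Each connected component of the $A_n$ crystal $B_1^{\ot L}$ has at most $(L+1)^{N^2}$ elements and contains one highest word. So the proportion $P_L$ of highest words is at least $(L+1)^{-N^2}$. In a uniform word, the frequency of a given pattern deviates from its mean with exponentially small probability. This proves the first claim.

Let $Q^a_k$ be the dimension of the $sl_N$ module whose highest weight is $k$ times the $a$th fundamental weight. Put $Q^0_k=Q^N_k=Q^a_0=1$. Weyl's dimension formula gives
\[
\theta^a_k=\frac{Q^{a-1}_kQ^{a+1}_k}{(Q^a_k)^2},\qquad1-\theta^a_k=\frac{Q^a_{k-1}Q^a_{k+1}}{(Q^a_k)^2}.
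\]
With $p_0=0$, equation (\ref{eq:rc}) gives $\Delta p_k=\CC\mu_k-L\delta_{k1}e_1$. Sum by parts in $k$. There is no term at infinity, since $p_k$ is eventually constant and $Q^a_{k+1}/Q^a_k\to1$. We get
\[
\sum_{a,k}p^a_k\log(1-\theta^a_k)=\sum_{a,k}(\Delta p^a_k)\log Q^a_k=-L\log N-\sum_{a,k}\mu^a_k\log\theta^a_k .
\]
Counting the riggings, we find that a configuration $\mu$ has probability
\[
P_L^{-1}\prod_{a,k}\binom{\mu^a_k+p^a_k}{\mu^a_k}(\theta^a_k)^{\mu^a_k}(1-\theta^a_k)^{p^a_k}.
\]
Each factor of the product is at most $1$. The factor $(a,k)$ is exponentially small in $L$ if $|\mu^a_k-\la^a_kp^a_k|>\varepsilon L$. There are only $e^{O(\sqrt L)}$ configurations. Hence $\mu^a_k=\la^a_kp^a_k+o(L)$ in probability.

Since $p^a_k\lesssim L$, every limit point of $p/L$ is a bounded solution of (\ref{eq:lin}) with $m=\un1$. By Lemma \ref{le:uniq} it equals $\sigma$, and so $\sigma\ge0$. If $\sigma^a_k=0$, then (\ref{eq:lin}) forces $\sigma$ to vanish at all neighbors of $(a,k)$, and it forces $(a,k)\ne(1,1)$. Therefore $\sigma>0$.

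Given $\mu$, each family is a uniform multiset in $[0,p^a_k]$. So, uniformly in $y$ and in probability, the number of its riggings $\le y$ is $\la^a_k[y]+o(L)$, where $[y]$ is the point of $[0,p^a_k]$ nearest to $y$. Let $(\hat u,\xi)$ be a limit point of $(u(f^\circ)/L,\,x/L)$. By Lemma \ref{le:conv} (1), $\hat u$ is a bounded solution of
\[
\Delta\hat u_k=\CC\Lambda_k[\hat u_k]-\xi\delta_{k1}e_1,
\]
where $[\,\cdot\,]$ now projects each coordinate to $[0,\sigma^a_k]$. Another solution is $\xi\sigma$. Since the projection is nondecreasing, Lemma \ref{le:uniq} applies to their difference. Thus $\hat u=\xi\sigma$, and the remaining limits follow.
\end{proof}

\subsection{Riggings seen from a typical site}
For real $y$ put
\[
\Nc^a_k(y)=\#\{i\mid r^a_{k,i}\le u^a_k(f^\circ)+y\}-\nu^a_k(f^\circ).
\]
Let $\zeta^a_k(y)$ be the jump of this function at the integer $y$. Let $Z^a_k=\sum_{|y|\le3k}\zeta^a_k(y)$ be the number of riggings in the window. Lemma \ref{le:conv} (1) reads
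\begin{equation}\label{eq:opt}
\Nc^a_k\bigl(u^a_k(m)-k-1\bigr)\le\nu^a_k(m)\le\Nc^a_k\bigl(u^a_k(m)+k\bigr).
\end{equation}
The case $m=0$ shows that $|\Nc^a_k(y)|\le Z^a_k$ for $-3k-1\le y\le3k$.

\begin{proposition}\label{pr:env}
The functions $\Nc^a_k$ are tight as $L\to\infty$. Every joint limit in law has the following properties.
\begin{enumerate}
\item The variables $\zeta^a_k(y)$ with $|y|>3k$ are independent, and $\zeta^a_k(y)=i$ with probability $(1-\theta^a_k)(\theta^a_k)^i$. Their mean is $\la^a_k$.
\item $\E\exp\bigl(c\sum_{\kappa\le k<2\kappa}Z^a_k\bigr)\lesssim1$, uniformly in $\kappa\ge1$.
\end{enumerate}
\end{proposition}

\begin{proof}
Condition on $\mu$, $x$ and $z(f^\circ)$. This fixes the windows. The riggings are then uniform on the set of all riggings that have this least minimizer.

Consider one family and drop its indices. Let $P_-$ and $P_+$ be the numbers of integers of $[0,p]$ to the left and to the right of the window. Let $\nu_-=\nu(f^\circ)$ and $\nu_+=\mu-\nu_-$. By Lemma \ref{le:lln} we may assume that $P_\pm\to\infty$ and $\nu_\pm/P_\pm\to\la$, for any given finite set of families.

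Condition also on all the other families. By Lemma \ref{le:win} (1) and (2), every arrangement with $\nu_-$ riggings to the left of the window and $\nu_+$ to the right is allowed. The number of multisets of size $i$ in $P$ points is $\binom{i+P-1}i$. Lowering $i$ by one multiplies this number by $i/(i+P-1)$. For $P=P_\pm$ and $i\le\nu_\pm$ this factor is at most $\theta+o(1)$.

There are $\binom{i+6k}i$ ways to put $i$ riggings in the window, and at most $i+1$ ways to divide them into those behind and those ahead. So the conditional probability that $Z=i$ is at most
\[
(i+1)\binom{i+6k}i(\theta+o(1))^i .
\]
Choose $c>0$ with $e^c\sup\theta^a_k<1$, and put $\beta=e^c\theta$. The conditional expectation of $e^{cZ}$ is asymptotically at most
\[
(1+6k\beta)(1-\beta)^{-6k-2}=\exp O(1/k).
\]
Successive conditioning and Fatou's lemma give the tightness of $Z^a_k$ and claim (2).

Now condition instead on the riggings in all the windows, together with their indices. By Lemma \ref{le:win} (2), the parts to the left and to the right of the windows are independent uniform multisets. Their densities tend to $\la^a_k$. By the ratio computed above, the occupation numbers of finitely many points converge to independent geometric variables. This proves (1) and the tightness.
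\end{proof}

By Lemma \ref{le:conv} (2), $\sup_k|z_k(m)|$ is bounded in terms of $m$ alone. So is $H(m)$. If $m$ is supported in $[1,k]$, then $D^a_k(m)$ is bounded independently of $L$, by Lemma \ref{le:sep} (1). Along a subsequence, the countably many variables $\eta$, $\Nc^a_k$, $z(m)$, $D^a_k(m)$ and $H(m)$ therefore converge jointly in law.

{\em From now on we work with such a limit.} In it, $\eta$ has the law $\Pb$. Since $H(m)$ and the carriers are finitary, they are the functions of $\eta$ defined in Section \ref{sec:bbs}. The relations (\ref{eq:du}), (\ref{eq:opt}) and Lemma \ref{le:sep} each involve finitely many discrete variables, so they remain valid.

\section{Fluctuations}\label{sec:fl}

For $K\ge1$ put
\[
M_k=\max\bigl(1,(K/k)^{13/4}\bigr),\qquad R_k=\max\bigl((K/k)^{7/4},(k/K)^{1/2}\bigr).
\]
We call $m$ {\em $K$-small} if $|\ub_k(m)|\le kM_k$ for all $k\ge1$. Roughly, at most $M_k$ solitons of size comparable to $k$ cross the origin under such an evolution. The exponents are chosen so that $3<13/4<2\cdot7/4$ and $7/4<2$.

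\subsection{Fluctuations of the ground state}

\begin{proposition}\label{pr:conc}
Let $m$ be $K$-small, put $d=u(m)-\ub(m)$, and let
\[
Y=\sup_{k\ge1}\frac{|d_k|/k+|d_{k+1}-d_k|}{R_k}.
\]
Then $\Pb(Y>s)\lesssim e^{-cs}$, uniformly in $m$ and $K$.
\end{proposition}

\begin{proof}
The increments of $u(m)$ are bounded and $R_k\ge1$, so $Y$ is finite. Put $\xi_k=\nu_k(m)-\Lambda_ku_k(m)$. By (\ref{eq:du}) and (\ref{eq:lin}),
\begin{equation}\label{eq:d}
\Delta d_k=\CC\Lambda_kd_k+\CC\xi_k,\qquad d_0=0 .
\end{equation}
In this proof $\kappa$ runs over the powers of $2$, and $J$ over the integer intervals in $[\kappa,2\kappa)$.

{\it Step 1: the noise along fixed curves.}
Fix $0<\varepsilon<1$. Let $S$ be the least number $\ge1$ such that
\begin{equation}\label{eq:S}
\Bigl|\sum_{k\in J}\bigl(\Nc^a_k(\ub^a_k+i\kappa)-\la^a_k(\ub^a_k+i\kappa)\bigr)\Bigr|\le SR_\kappa+\varepsilon|i|
\end{equation}
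for all $a$, $\kappa$, $J$ and all $i\in\Z$. We claim that $\Pb(S>s)\lesssim e^{-cs}$, with constants depending also on $\varepsilon$.

By Proposition \ref{pr:env} (1), the $k$th summand is, up to sign, a centered sum of at most $|\ub^a_k+i\kappa|$ geometric variables, plus an error $O(Z^a_k+1/k)$. The geometric variables are all independent. By Proposition \ref{pr:env} (2), for large $s$ the total error over $[\kappa,2\kappa)$ exceeds $sR_\kappa/2$ with probability $\lesssim e^{-csR_\kappa}$.

Each geometric variable satisfies $\log\E e^{\beta(\zeta-\la)}\lesssim\la\beta^2$ for $|\beta|\le c$. Their means add up to $O(M_\kappa+|i|)$. The maximal Bernstein inequality shows that some sum over an interval $J$ exceeds $y=sR_\kappa/2+\varepsilon|i|$ in absolute value with probability
\[
\lesssim\exp\Bigl(-c\min\Bigl(y,\frac{y^2}{M_\kappa+|i|}\Bigr)\Bigr).
\]
The sum of these bounds over $|i|>M_\kappa$ is $\lesssim e^{-csR_\kappa}$. The sum over $|i|\le M_\kappa$ is
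\[
\lesssim M_\kappa\exp\bigl(-cs\min(R_\kappa,R_\kappa^2/M_\kappa)\bigr).
\]
The last minimum is at least $\max(K/\kappa,\kappa/K)^{1/4}$. Summing over $\kappa$ proves the claim.

{\it Step 2: the noise along the minimizer.}
Fix a positive integer $P$, a color $a$ and an interval $J$. Cut $J$ into at most $P+1$ intervals $J'$ of diameter at most $\kappa/P$. On each $J'$, the oscillation of $d^a$ is $\lesssim YR_\kappa\kappa/P$. So there are integers $i_\pm$ such that
\[
i_-\kappa\le d^a_k-k-1,\qquad d^a_k+k\le i_+\kappa\qquad(k\in J'),
\]
with $i_+-i_-\lesssim YR_\kappa/P+1$ and $|i_\pm|\lesssim YR_\kappa+1$.

Since $\Nc^a_k$ is nondecreasing, (\ref{eq:opt}) places $\nu^a_k(m)$ between the two numbers $\Nc^a_k(\ub^a_k+i_\pm\kappa)$. Then (\ref{eq:S}) gives
\[
\Bigl|\sum_{k\in J'}\xi^a_k\Bigr|\le(i_+-i_-)\sum_{k\in J'}\kappa\la^a_k+SR_\kappa+\varepsilon\max|i_\pm| .
\]
Sum over $J'$ and use $\sum_{k\in J}\kappa\la^a_k\lesssim1$. We obtain
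\begin{equation}\label{eq:xi}
\Bigl|\sum_{k\in J}\xi_k\Bigr|\lesssim WR_\kappa,\qquad W=(P^{-1}+\varepsilon P)Y+PS,
\end{equation}
where the implied constant does not depend on $P$ or $\varepsilon$.

{\it Step 3: inversion.}
Let $y_k$ and $g_k$ be the $\omega_j$-components of $d_k$ and $\CC\xi_k$. We claim that
\begin{equation}\label{eq:green}
y_k=-\psi_j(k)\sum_{i\le k}\varphi_j(i)g_i-\varphi_j(k)\sum_{i>k}\psi_j(i)g_i .
\end{equation}
The weights $\varphi_j$ and $\psi_j$ are monotone. Abel summation on each dyadic block, with (\ref{eq:xi}) and (\ref{eq:asy}), gives
\[
\Bigl|\sum_{i\le k}\varphi_j(i)g_i\Bigr|\lesssim W\sum_{\kappa\le k}\kappa^{j+1}R_\kappa\lesssim Wk^{j+1}R_k,
\]
\[
\Bigl|\sum_{i>k}\psi_j(i)g_i\Bigr|\lesssim W\sum_{\kappa>k/2}\kappa^{-j}R_\kappa\lesssim Wk^{-j}R_k .
\]
Here we used $j+1>7/4$ and $j>1/2$. So the right side of (\ref{eq:green}) converges and is $O(WkR_k)$. Extended by $0$ at $k=0$, it solves the $j$th component of (\ref{eq:d}). It therefore differs from $y$ by a multiple of $\varphi_j$. Both are $o(k^2)$, so the multiple is zero. This proves (\ref{eq:green}).

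The difference $y_{k+1}-y_k$ is given by (\ref{eq:green}) with the prefactors $\psi_j(k)$ and $\varphi_j(k)$ replaced by their increments. It is thus $O(WR_k)$. Altogether $Y\lesssim W$. Choosing first $P$ large and then $\varepsilon$ small, we conclude that $Y\lesssim S$.
\end{proof}

\subsection{Fluctuations of the height}
Proposition \ref{pr:conc} controls the levels up to $K$. We control the higher levels by comparison with spatial translations, along which the height is a random walk.

\begin{proposition}\label{pr:up}
If $m$ is $K$-small and supported in $[1,K]$, then
\[
\Pb\bigl(|H(m)|>sK\bigr)\lesssim\exp(-cs^{1/8}).
\]
\end{proposition}

\begin{proof}
The hypotheses persist when $K$ is increased. So we may assume that $K$ is a large integer, and also that $s$ is large.

By (\ref{eq:A}) and (\ref{eq:asy}), the bound $|\ub_K(m)|\le K$ implies $|\ub_{K+1}(m)-\ub_K(m)|\lesssim1$. Since $\CC z_{K+1}(m)=u_K(m)-u_{K+1}(m)$, Proposition \ref{pr:conc} gives
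\[
|z_{K+1}(m)|+|u_K(m)|/K\lesssim1+Y .
\]

Put $m^\pm=\pm\lceil sK^2\rceil\un1$. Then $|\ub_k(m^\pm)|\lesssim sK^2/k$, so $m^\pm$ is $K'$-small for some $K'\asymp\sqrt sK$. Let $Y^\pm$ be the corresponding variables from Proposition \ref{pr:conc}. The weight at level $K$ is now of order $s^{7/8}$. For large $K$ the term $j=1$ dominates the increment of (\ref{eq:A}). By (\ref{eq:pos}) and (\ref{eq:asy}), for every $a$,
\[
\pm z^a_{K+1}(m^\pm)\ge cs-O(s^{7/8}Y^\pm),\qquad|u_K(m^\pm)|/K\lesssim s+s^{7/8}Y^\pm .
\]

Let $c'>0$ be small. Outside an event of probability $\lesssim\exp(-cs^{1/8})$, we have $Y,Y^\pm\le c's^{1/8}$ and, by Hoeffding's inequality, $|H(m^\pm)|\le sK$. In that case Lemma \ref{le:sep} (2) gives
\[
D^a_K(m^-)\le D^a_K(m)\le D^a_K(m^+).
\]
By Lemma \ref{le:sep} (1), the outer terms are $O(sK)$. The same lemma then gives $H^a(m)=O(sK)$. The $H^a$ determine $H$, because the coordinates of $H$ add up to zero.
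\end{proof}

\section{Proof of Theorem \ref{th:main}}\label{sec:proof}

In this section the constants may depend also on $l$, on the order of a moment, and on a fixed macroscopic time $s$.

\subsection{Tightness}
For $t\in\Z$ put $m(t)=\lfloor vt\rfloor\un1-t\un l$. By (\ref{eq:phi}),
\begin{equation}\label{eq:At}
A_1(m(t))=O(1),\qquad A_2(m(t))=-\chi t+O(1),\qquad A_j(m(t))=O(|t|).
\end{equation}
Thus the choice of $v$ cancels the slowest mode. For $t\ne0$, (\ref{eq:ubar}) and (\ref{eq:A}) give
\begin{equation}\label{eq:ut}
|\ub_k(m(t))|\lesssim k^{-1}+|t|k^{-2}.
\end{equation}
So $m(t)$ is $K$-small for some $K\asymp|t|^{1/3}$. By Proposition \ref{pr:up}, $\|H(m(t))\|_p\lesssim|t|^{1/3}$ for every $p<\infty$. Also $\|H(x\un1)\|_p\lesssim|x|^{1/2}$. By (\ref{eq:coc}) and the invariance of $\Pb$,
\begin{equation}\label{eq:hol}
\|\hh_K(x,s)-\hh_K(x',s')\|_p\lesssim|x-x'|^{1/2}+|s-s'|^{1/3}.
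\end{equation}
Below the lattice spacing this follows from the Lipschitz continuity of $h$. By Kolmogorov's criterion the fields $\hh_K$ are tight. All powers of their values are uniformly integrable. Donsker's theorem identifies the limit $B$ of $\hh_K(\cdot,0)$.

\begin{remark}
For $n=1$ only the mode $j=1$ exists, so $\ub_k(m(t))=O(1/k)$ for $k\ge l$. Then $m(t)$ is $K$-small with $K\asymp|t|^{4/13}$, and the scaling limit is constant in time. The hypothesis $n\ge2$ is therefore necessary.
\end{remark}

\subsection{Carriers of macroscopic capacity}
A carrier of capacity proportional to $K$ acts on the rescaled height in a single step. The limit is a relative of the Pitman transform used in \cite{CKST}. It is given by last passage percolation on a cylinder, which also enters the box-ball system in \cite{IMSS}.

\begin{lemma}\label{le:car}
Let $q/K\to\delta>0$. For either sign, the pair of linearly interpolated functions
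\[
x\mapsto K^{-1}H(K^2x\un1),\qquad x\mapsto K^{-1}H(K^2x\un1\pm\un q)
\]
converges in law to $(B,\Psi^\pm_\delta(B))$, where $\Psi^\pm_\delta$ is a measurable map depending only on $\delta$ and $N$.
\end{lemma}

\begin{proof}
We treat the sign $-$; the other sign is its mirror image. Both functions have the increments of a rescaled random walk and a bounded value at $0$. So the pair is tight. By (\ref{eq:H}), their difference is the centered and rescaled carrier of $T_q$. It suffices to show that in every limit the carrier is one and the same function of $B$.

Encode a carrier $c$ by a sequence $(\vartheta_i)_{i\in\Z}$, defined up to an additive constant, with $\vartheta_i-\vartheta_{i-1}=c_i$. Indices of letters are taken mod $N$, so $\vartheta_{i+N}=\vartheta_i+q$. Meeting the letter $b$ replaces $\vartheta_i$ by
\[
\min_{i'\ge i}\bigl(\vartheta_{i'}-1_{\{i'+1\equiv b\}}\bigr).
\]
Iterate this rule from $x_0$ to $x$, and write $h=h(\cdot,0)$. Up to a constant independent of $i$,
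\begin{equation}\label{eq:lpp}
\vartheta_i(x)=\min\Bigl\{\vartheta_{i+r}(x_0)-\sum_{j=0}^r\bigl(h_{i+j+1}(y_j)-h_{i+j+1}(y_{j+1})\bigr)\Bigr\}.
\end{equation}
The minimum is over $r\ge0$ and $x=y_0\ge y_1\ge\cdots\ge y_{r+1}=x_0$. The $y_j$ may be taken real, since $h$ is linear between integers. The formula is compatible with rescaling, and it makes sense for any continuous $h$ and any capacity $\delta>0$.

On a compact set of paths, $|h(y)-h(y')|\le\varepsilon+C_\varepsilon|y-y'|$. The sum in (\ref{eq:lpp}) is then at most $(r+1)\varepsilon+C_\varepsilon(x-x_0)$, while $\vartheta_{i+r}-\vartheta_i\ge\delta\lfloor r/N\rfloor$. Taking $\varepsilon<\delta/(2N)$, we see that only bounded $r$ matter. Hence (\ref{eq:lpp}) is jointly continuous in the path and the initial carrier. It therefore holds in every limit, with $h=B$.

It remains to show that the initial carrier is forgotten. The map (\ref{eq:lpp}) is monotone in $\vartheta$ and commutes with adding constants. So it does not increase the oscillation of the difference of two sequences. If $h$ has the constant slope $(1,0,\ldots,0)-\one/N$ on an interval of length $\delta$, it sends every carrier to $(\delta,0,\ldots,0)$. By continuity and compactness, all outputs lie within $\varepsilon$ of each other when $h$ is in a suitable neighborhood of this path. Almost surely, the increments of $B$ lie in that neighborhood on infinitely many of the intervals $[-(i+1)\delta,-i\delta]$. Hence (\ref{eq:lpp}) converges as $x_0\to-\infty$, modulo constants, to a limit that does not depend on the initial carriers. This limit is the required function of $B$.
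\end{proof}

\subsection{Convergence}
We replace the $O(K^3)$ steps of $T_l$ by a bounded number of steps with large carriers. Fix $s$, put $t=\lfloor K^3s/\chi\rfloor$, and let $q=\lfloor\delta K\rfloor$ with $0<\delta<1$. Let $\gamma>0$ be the leading coefficient of $\varphi_2$. The Vandermonde system
\[
\sum_{i=1}^n\beta_i\,i^{j+1}=-\gamma^{-1}s\,\delta^{-3}\,1_{\{j=2\}}\qquad(1\le j\le n)
\]
has a unique real solution, and $\beta_i=O(\delta^{-3})$. Put
\[
m^\delta=\sum_{i=1}^n\lfloor\beta_i\rfloor\un{iq},\qquad m'=m(t)-m^\delta .
\]
The integers $\lfloor\beta_i\rfloor$ depend neither on $K$ nor on $l$.

Let $K$ be large in terms of $\delta$. By (\ref{eq:At}) and the choice of the $\beta_i$, we have $A_j(m')=O(q^{j+1})$ for all $j$. So (\ref{eq:A}) gives
\[
|\ub_k(m')|\lesssim q^2/k\qquad(k\ge nq).
\]
For $k\le nq$, (\ref{eq:ubar}) gives $|\ub_k(m^\delta)|\lesssim\delta^{-3}k$. Together with (\ref{eq:ut}) this yields
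\[
|\ub_k(m')|\lesssim k(K/k)^3\qquad(k\le nq).
\]
The constants do not depend on $\delta$. It follows that $m'$ is $K'$-small and supported in $[1,K']$, for some $K'\asymp K^{12/13}q^{1/13}$. Proposition \ref{pr:up} and (\ref{eq:coc}) give, for every $y\in\Z$,
\begin{equation}\label{eq:app}
K^{-1}\bigl\|H(y\un1+m(t))-H(y\un1+m^\delta)\bigr\|_2\lesssim\delta^{1/13}.
\end{equation}

The evolution $m^\delta$ consists of a fixed finite sequence of steps $\pm\un{iq}$. Each step preserves $\Pb$, so Lemma \ref{le:car} applies to each of them in turn. Hence $K^{-1}H(K^2x\un1+m^\delta)$ converges, jointly with the initial height, to a measurable function $\hh^\delta(x,s)$ of $B$. This function does not depend on $l$.

Let $\hh$ be any subsequential limit of $\hh_K$, and let $B=\hh(\cdot,0)$. By (\ref{eq:app}) and Fatou's lemma,
\begin{equation}\label{eq:lim}
\|\hh(x,s)-\hh^\delta(x,s)\|_2\lesssim\delta^{1/13}.
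\end{equation}
Thus $\hh(x,s)$ is the $L^2$ limit of $\hh^\delta(x,s)$ as $\delta\to0$. It is a function of $B$, and this function depends neither on the subsequence nor on $l$. This proves the convergence.

The scale invariance follows from $\hh_{\rho K}(x,s)=\rho^{-1}\hh_K(\rho^2x,\rho^3s)$. By (\ref{eq:coc}) and the invariance of $\Pb$, the field $\hh(x_0+\cdot,s_0+\cdot)-\hh(x_0,s_0)$ has the same law as $\hh$. It is therefore the same function of its own initial condition. In particular $\Phi_s$ preserves the law of $B$, and $\Phi_s\Phi_{s'}=\Phi_{s+s'}$. Parts (1) and (2) are proved.

\subsection{Nontriviality}
The cyclic symmetry of $R$ shows that $c_n$ does not depend on $b$, and $c_n<\infty$ by (\ref{eq:hol}). Suppose that $c_n=0$. By scale invariance and continuity, $\hh_1(0,s)=0$ for all $s\in[0,1]$, almost surely. Put $t=\lfloor K^3/\chi\rfloor$ and $k=\lfloor\delta K\rfloor$. We estimate $D^1_k(m(t))$ in two ways.

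First, (\ref{eq:A}), (\ref{eq:At}) and (\ref{eq:pos}) show that, for $K$ large in terms of $\delta$,
\[
(\CC^{-1}\ub_k(m(t)))^1\le-cK\delta^{-2}.
\]
Indeed the mode $j=2$ has this size and sign, and the other modes are $o(K)$. This is where $n\ge2$ is essential. Proposition \ref{pr:conc} gives $|u_k(m(t))-\ub_k(m(t))|\lesssim YK\delta^{-3/4}$, and we know that $\|H(m(t))\|_2\lesssim K$. By Lemma \ref{le:sep} (1), we can fix $\delta$ so small that
\begin{equation}\label{eq:D0}
\limsup_{K\to\infty}\Pb\bigl(D^1_k(m(t))=0\bigr)<2^{-n}.
\end{equation}

Second, join $0$ to $m(t)$ by a path with steps $\un1$ and $-\un l$ that stays within a bounded distance of the straight segment. Let $y(m)$ be the number of letters $1$ in the carrier of $T_k$ acting on $\eta^m$, on the bond $(0,1)$. By (\ref{eq:H}) and (\ref{eq:coc}),
\[
y(m)-y(0)=H_1(m;\eta)-H_1(m;T_k\eta).
\]
Both $\eta$ and $T_k\eta$ have the law $\Pb$. By our assumption and the locally uniform convergence, both terms on the right are $o(K)$ in probability, uniformly along the path. The carrier is uniform in $B_k$, so $\Pb(y(0)\ge k/2)\to2^{-n}$. Hence, with probability at least $2^{-n}-o(1)$, we have $y(m)\ge l$ along the whole path. On this event Lemma \ref{le:sep} (3) shows that $D^1_k$ is constant along the path, so $D^1_k(m(t))=0$. This contradicts (\ref{eq:D0}) and completes the proof of Theorem \ref{th:main}. \hfill$\square$

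\subsection{Proof of Corollary \ref{co:main}}
Take $K=(\chi t)^{1/3}$. The first claim is the convergence of the second moment of $\hh_K(0,1)$.

By translation invariance, the second difference in $x$ of $\E h_b(x,t)^2$ equals $2G(x,t)$. Sum by parts twice. The second moments converge, and by (\ref{eq:hol}) they do so locally uniformly. This gives the second claim.

Put $\Gamma(x)=\E\,\hh_b(x,1)^2$ and $\varsigma=(N-1)/N^2$. Suppose that the limiting distribution is $g\mapsto\varsigma g(0)$. Then $\Gamma(x)-\varsigma|x|$ is affine. The variables $\hh_b(x,1)-\hh_b(0,1)$ and $B_b(x)$ both have variance $\varsigma|x|$. Their covariance is
\[
\tfrac12\bigl(\Gamma(x)+\Gamma(-x)-2\Gamma(0)\bigr)=\varsigma|x|,
\]
so they are equal. Thus $\hh_b(x,1)-B_b(x)$ does not depend on $x$. This says that $\hh_b(0,1)$ is a shift invariant function of the increments of $B$. By ergodicity it is constant, and its mean is zero. This contradicts $c_n>0$. \hfill$\square$

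\section{Summary}\label{sec:sum}

We have proved that the $A^{(1)}_n$ box-ball system at infinite temperature has dynamical exponent $3/2$, for all $n\ge2$ and $l\ge2$. We have also constructed its scaling limit, which (\ref{eq:lim}) expresses through the last passage transforms (\ref{eq:lpp}) of Brownian motion.

The tau function enters through the variational problem (\ref{eq:F}). Convexity orders its minimizers at large scales (Lemma \ref{le:sep}). The riggings provide independent noise (Proposition \ref{pr:env}), and the minimizer follows the linear equation (\ref{eq:lin}) up to a smaller error (Proposition \ref{pr:conc}). The bounded modes of that equation decay like $k^{-1},\ldots,k^{-n}$. The first mode is a translation with velocity $v$. The second is the superdiffusive flow, and the others vanish in the limit.

We have not computed $c_n$ or the law of $\hh(0,1)$. The proof also depends on the exact linearization available at $q=0$, so it does not settle the corresponding question for the Heisenberg chain.

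\end{document}
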